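\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsfonts}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{propo}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\wX}{\widetilde{X}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}

\title[]{On the spectral bands of negatively curved surface covers}
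\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The eigenvalues of a large random cover of a closed surface are distributed according to the spectrum of the universal cover. In variable curvature, little is known about this spectrum above its bottom $\lambda_0$. We prove that for \emph{every} smooth metric on a closed surface of genus at least two, the Laplacian of the universal cover has no eigenvalue, and its absolutely continuous spectrum is its whole spectrum. The second fact follows from the inequality $N'\geq c\dist(N,\Z)^{1/3}$ for the integrated density of states, in which the exponent is sharp. We deduce that the eigenvalues of random covers of degree $n$ fill every spectral band with positive density and have multiplicity $o(n)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a closed, connected, oriented surface of genus at least two, with a smooth Riemannian metric. The main case of interest is that of variable negative curvature, but no curvature assumption will be needed. We write $X=\Gamma\backslash\wX$, where $\wX$ is the universal cover, and we denote by $\Delta$ the positive Laplacian of $L^2(\wX)$ and by $\lambda_0>0$ the bottom of its spectrum. A homomorphism $\Gamma\to\mathcal S_n$, chosen uniformly at random, defines a random cover $X_n\to X$ of degree $n$.

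The spectral gap of $X_n$ is now understood. Hide, Moy and Naud \cite{HMN} proved, in negative curvature, that strong convergence of the permutation representations rules out new eigenvalues below $\lambda_0-\varepsilon$. Magee, Puder and van Handel \cite{MPV} proved that strong convergence holds in probability. This paper is about what happens \emph{above} $\lambda_0$. There, the eigenvalues of $X_n$ follow the \emph{density of states} of the universal cover,
$$\mu(A)=\Tr\big(\mathbf 1_\cF\,\mathbf 1_A(\Delta)\,\mathbf 1_\cF\big),\qquad N(\lambda)=\mu([0,\lambda]),$$
where $\cF$ is a fundamental domain for $\Gamma$. The measure $\mu$ has the same null sets as the spectral resolution of $\Delta$.

In constant curvature, $\mu$ is the Plancherel measure, with its explicit density. In variable curvature two basic questions arise. Can $\wX$ carry an $L^2$ eigenfunction? In terms of random covers, can a positive proportion of the eigenvalues of $X_n$ pile up at a single energy? And does $\wX$ have any absolutely continuous spectrum?

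Questions of this kind have a long history for Cartan--Hadamard manifolds, see for instance Xavier \cite{Xavier}, Donnelly--Garofalo \cite{DG} and Ballmann--Polymerakis \cite{BP}. The known criteria require convexity or symmetry conditions which a general periodic metric does not satisfy. Periodicity alone is not enough either. Kobayashi, Ono and Sunada \cite{KOS} found infinite Galois covers of closed manifolds which have eigenvalues, and a constant magnetic field produces them on the hyperbolic plane. To our knowledge both questions were open for closed surfaces of variable curvature. We answer them for all metrics.

\begin{thm}\label{main1}
The Laplacian of $L^2(\wX)$ has no eigenvalue. Moreover, for each $\Lambda>0$ there is $C>0$ such that every interval $J\subset[0,\Lambda]$ of length $0<|J|\leq 1/2$ satisfies
$$\mu(J)\leq \frac{C}{\log(1/|J|)}.$$
\end{thm}

For a two-dimensional torus with an arbitrary smooth metric, the absence of eigenvalues on the universal cover is due to Morame \cite{Morame}. Our proof also shows that the maximal abelian cover of $X$ has purely absolutely continuous spectrum (Proposition~\ref{abelian}). The second result is a bound in the opposite direction.

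\begin{thm}\label{main2}
For each $\Lambda>0$ there is $c>0$ such that, for Lebesgue-almost every $\lambda\in[0,\Lambda]$,
$$N'(\lambda)\geq c\,\dist\big(N(\lambda),\Z\big)^{1/3}.$$
\end{thm}

The exponent is optimal. For a hyperbolic metric, $N(\frac14+x)\asymp x^{3/2}$ and $N'(\frac14+x)\asymp x^{1/2}$ for small $x>0$. Together, the two theorems give the following description of the spectrum.

\begin{cor}\label{bands}
There are numbers $\lambda_0=a_1<b_1\leq a_2<b_2\leq\cdots$ tending to infinity such that
$$\Sp(\Delta)=\Sp_{\rm ac}(\Delta)=\bigcup_{k\geq1}[a_k,b_k],\qquad \mu([a_k,b_k])=1,$$
and $N'>0$ almost everywhere on $\Sp(\Delta)$. For each $\Lambda$ there is $c>0$ such that $\mu(J)\geq c|J|^{3/2}$ for every interval $J\subset\Sp(\Delta)\cap[0,\Lambda]$.
\end{cor}

It was known that $N$ is an integer in spectral gaps, and hence that $\Sp(\Delta)$ is a locally finite union of intervals and points. This follows from the $K$-theory of $\Gamma$, see \cite{Kasparov,BS}. That argument neither excludes isolated points nor gives information on the spectral type, and we do not use it. In negative curvature, the order $x^{3/2}$ of $N(\lambda_0+x)$ follows from the local limit theorem of Ledrappier and Lim \cite{LL}. Corollary~\ref{bands} gives the corresponding lower bound at every point of the spectrum. For random covers we obtain the following.

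\begin{thm}\label{main3}
For each $\Lambda>0$ there are $c,C>0$ such that, for every $\varepsilon>0$, the following holds with probability tending to one as $n\to\infty$. For every interval $J\subset[0,\Lambda]$ with $0<|J|\leq1/2$, the number of eigenvalues of $X_n$ in $J$, with multiplicity, is at most
$$\Big(\frac{C}{\log(1/|J|)}+\varepsilon\Big)n,$$
and it is at least $(c|J|^{3/2}-\varepsilon)n$ if $J\subset\Sp(\Delta)$. In particular the largest multiplicity of an eigenvalue of $X_n$ in $[0,\Lambda]$ is $o(n)$ in probability.
\end{thm}

Much stronger multiplicity bounds hold in constant curvature, see Kim--Tao \cite{KT}. In variable negative curvature, sublinear bounds for the first non-zero eigenvalue are due to Letrouit and Machado \cite{LM}.

Our results do not exclude singular continuous spectrum superimposed on the absolutely continuous one. Periodic Jacobi matrices on trees have none \cite{ABS}, which suggests the following statement. We have not been able to prove it.

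\begin{conj}
The spectrum of $\Delta$ on $L^2(\wX)$ is purely absolutely continuous.
\end{conj}

\bigskip
The difficulty behind both theorems is that neither of the usual tools is available. There is no Floquet theory, because $\Gamma$ is not virtually abelian. There is no scattering theory, because the metric does not approach a model at infinity.

For Theorem~\ref{main1} we keep Thomas' idea of a complex quasi-momentum \cite{Thomas}, and replace Floquet theory by the subharmonicity of a von Neumann determinant, in the spirit of Craig--Simon \cite{CS} and Brown \cite{Brown}. This reduces the theorem to a Carleman estimate whose weight is a multivalued harmonic function. In genus at least two such a weight has critical points. We treat them by stationary phase, as Bukhgeim \cite{Bukhgeim} and Guillarmou--Tzou \cite{GT} did for inverse problems. On a closed surface there is a further obstruction, coming from antiholomorphic forms. We remove it by choosing the large parameter so that the contributions of all critical points have the same phase.

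For Theorem~\ref{main2} we insert a magnetic flux tube at a point and move this point over $X$. This expresses $N(\lambda)$ as an integer plus an error which is cubic in the local density of states. The construction is inspired by Connes' proof that the reduced $C^*$-algebra of a free group has no non-trivial projection \cite{Connes}, and by flux insertion arguments in physics \cite{Oshikawa}. The new point is that it works inside the spectrum, with no gap.

\bigskip
In \S\ref{sec:heat} we use the heat kernel to bound commutators in terms of $\mu$. In \S\ref{sec:geom} we collect facts on flat bundles and harmonic forms. Theorem~\ref{main1} is proved in \S\ref{sec:main1}. Theorem~\ref{main2} is proved in \S\ref{sec:main2}, which ends with the proofs of Corollary~\ref{bands} and Theorem~\ref{main3}. We write $A\lesssim B$ when $A\leq CB$ for a constant depending only on $X$, $\Lambda$ and the auxiliary choices made once and for all.

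\section{The heat kernel and the density of states}\label{sec:heat}

We identify $\wX$ conformally with the unit disc $\D$, so that $\Gamma$ is a cocompact Fuchsian group. We denote by $d$ the hyperbolic distance, which is bi-Lipschitz to the Riemannian one, and put $|\gamma|=d(0,\gamma0)$. There are $O(\e^R)$ elements with $|\gamma|\leq R$. We take $\cF$ bounded. Let $T_\gamma$ be the unitary translation by $\gamma$ on $L^2(\wX)$, and let $e_\gamma$ be the multiplication by $\mathbf 1_{\gamma\cF}$.

The bounded operators commuting with all $T_\gamma$ form a von Neumann algebra $\cM$, with the faithful normal trace $\tau(A)=\Tr(e_1Ae_1)$, see \cite{Atiyah}. The \emph{dimension} of a closed $\Gamma$-invariant subspace is the trace of its orthogonal projection. It is preserved by bounded equivariant isomorphisms. Put $E(A)=\mathbf 1_A(\Delta)$, so that $\mu(A)=\tau(E(A))$. Since $\tau$ is faithful, $E(A)=0$ if and only if $\mu(A)=0$. In particular the eigenvalues of $\Delta$ are the atoms of $\mu$.

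We write $\|\cdot\|_2$ for the Hilbert--Schmidt norm. The Gaussian upper bound for the heat kernel \cite{CLY} gives, for fixed $t>0$ and some $c>0$,
\begin{equation}\label{gauss}
\|e_\gamma\,\e^{-t\Delta}e_{\gamma\delta}\|_2\lesssim_t \e^{-c|\delta|^2}.
\end{equation}
Put $K=\e^{-\Delta}$. Writing $K=K^{1/2}K^{1/2}$ and inserting the $e_\gamma$, we see from \eqref{gauss} that $e_\gamma K$ is trace class. Hence, for every bounded Borel function $f$ with bounded support,
\begin{equation}\label{traceclass}
e_\gamma f(\Delta)\ \text{ is trace class, and }\ \Tr\big(e_\gamma f(\Delta)\big)=\int f\,\dd\mu .
\end{equation}
In particular $\mu$ is finite on bounded sets.

\begin{lem}\label{RD}
Let $\mathbf 1_R=\sum_{|\gamma|\leq R}e_\gamma$. There is $p>0$ such that $\|E(A)\mathbf 1_R\|\lesssim(1+R)^p\mu(A)^{1/2}$ for all Borel sets $A$ and all $R\geq0$.
\end{lem}

\begin{proof}
The group $\Gamma$ has the rapid decay property \cite{Jolissaint}: if $f:\Gamma\to\C$ is supported in $\{|\gamma|\leq R\}$, then $T_f=\sum f(\gamma)T_\gamma$ has norm $\lesssim(1+R)^p\|f\|_{\ell^2}$. Let $(v_i)$ be an orthonormal basis of $L^2(\cF)$. Any $u\in\Ran\mathbf 1_R$ can be written $\sum_iT_{f_i}v_i$, with $f_i$ supported in that ball and $\sum\|f_i\|_{\ell^2}^2=\|u\|^2$. Then $E(A)u=\sum_iT_{f_i}E(A)v_i$. We conclude by Cauchy--Schwarz, since $\sum_i\|E(A)v_i\|^2=\mu(A)$.
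\end{proof}

We identify a bounded function $b:\Gamma\to\C$ with the operator $\sum b(\gamma)e_\gamma$. We denote by $\Lip(b)$ its Lipschitz constant as a function of the point $\gamma0\in\D$, for the \emph{Euclidean} distance. Since $1-|x|^2\leq4\e^{-d(0,x)}$, integration along a geodesic gives
\begin{equation}\label{lip}
|b(\gamma)-b(\gamma\delta)|\lesssim\Lip(b)\,\e^{-|\gamma|+|\delta|}.
\end{equation}

\begin{lem}\label{comm}
If $\Lip(b)\leq1$ then $\|[b,K]\|_2\lesssim1$, and for all Borel sets $A,B$,
$$\|E(A)[b,K]E(B)\|_2^2\lesssim\mu(A)\min(\mu(B),1).$$
\end{lem}

\begin{proof}
The first bound follows from \eqref{gauss}, \eqref{lip} and $\sum\e^{-2|\gamma|}<\infty$. For the second, write $[b,K]=\sum_{\delta\in\Gamma}\sum_{R\in\mathbb N}K_{\delta,R}$, where
$$K_{\delta,R}=\sum_{R\leq|\gamma|<R+1}\big(b(\gamma)-b(\gamma\delta)\big)e_\gamma Ke_{\gamma\delta}.$$
The terms of this sum have orthogonal ranges and orthogonal supports, so $\|K_{\delta,R}\|\lesssim\e^{-R+|\delta|-c|\delta|^2}$. Moreover $K_{\delta,R}=\mathbf 1_{R+1}K_{\delta,R}\mathbf 1_{R+1+|\delta|}$, and $\|E(A)\mathbf 1_{R+1}\|_2^2\lesssim\e^R\mu(A)$. By Lemma~\ref{RD},
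$$\|E(A)K_{\delta,R}E(B)\|_2\lesssim\e^{-R/2+|\delta|-c|\delta|^2}(2+R+|\delta|)^p\,\mu(A)^{1/2}\min(\mu(B),1)^{1/2}.$$
This is summable in $R$ and $\delta$.
\end{proof}

For $\lambda\in[0,\Lambda]$ and $0<\eta\leq1$, put
$$P=P(\lambda,\eta)=\int_{|y-\lambda|\leq2}\frac{\eta\,\dd\mu(y)}{\eta^2+(y-\lambda)^2}.$$
Then $\mu([\lambda-\eta,\lambda+\eta])\leq2\eta P\lesssim1$. By Fatou's theorem, $P\to\pi N'(\lambda)$ as $\eta\to0$, for almost every $\lambda$.

\begin{propo}\label{window}
Let $f$ be smooth on $[0,\infty)$ and supported in $[0,\Lambda+1]$. Then $\|[b,f(\Delta)]\|_2\lesssim\Lip(b)\|f\|_{C^1}$. If moreover $f$ is supported in $I=[\lambda-\eta,\lambda+\eta]$ and $|f|+\eta|f'|\lesssim1$, then
$$\|[b,f(\Delta)]\|_2^2\lesssim\Lip(b)^2\,(P^2+\eta P).$$
\end{propo}

\begin{proof}
Assume $\Lip(b)\leq1$. Left and right multiplication by $K$ are commuting self-adjoint operators on the Hilbert space of Hilbert--Schmidt operators. So there is a finite measure $\kappa$ on $[0,\infty)^2$ with $\kappa(A\times B)=\|E(A)[b,K]E(B)\|_2^2$, and
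$$\|[b,f(\Delta)]\|_2^2=\iint\Phi^2\,\dd\kappa,\qquad\Phi(x,y)=\Big|\frac{f(x)-f(y)}{\e^{-x}-\e^{-y}}\Big|,$$
where $\Phi$ is extended continuously to the diagonal. This standard formula is immediate when $f(x)$ is a polynomial in $\e^{-x}$, and follows in general by $C^1$ approximation. It gives the first bound.

In the second case $\Phi$ vanishes unless $x\in I$ or $y\in I$. Taking adjoints, we may assume $x\in I$. Then $\Phi\lesssim(\eta+|y-\lambda|)^{-1}$ if $|y-\lambda|\leq2$, and $\Phi\lesssim1$ otherwise. By Lemma~\ref{comm}, $\kappa\lesssim\mu\otimes\mu$ and $\kappa(I\times[0,\infty))\lesssim\mu(I)$. Hence the integral is $\lesssim\mu(I)(P/\eta+1)\lesssim P^2+\eta P$.
\end{proof}

\section{Geometric preliminaries}\label{sec:geom}

\subsection{Flat bundles}
Let $\rho$ be a unitary representation of $\Gamma$ on a separable Hilbert space, and let $\cE$ be the associated flat bundle over $X$. We view sections and forms of $\cE$ as equivariant vector-valued objects on $\wX$, and we compute their norms over $\cF$. We say that $\cE$ has a \emph{gap} $c_0>0$ if $\|\nabla v\|\geq c_0\|v\|$ for all sections $v$.

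A non-trivial character gives a bundle with a gap. So does the regular representation. Indeed its $L^2$ sections identify with $L^2(\wX)$, compatibly with differential operators lifted from $X$, and $\lambda_0>0$ because the Dirichlet energy is conformally invariant.

Put $D=\sqrt2\,\bar\partial$, acting from sections to $(0,1)$-forms. Since $\cE$ is flat,
$$D^*D=\Delta,\qquad\|\nabla v\|=\|Dv\|=\sqrt2\,\|\partial v\|.$$
The kernel $\cA$ of $D^*$ consists of the antiholomorphic forms. Suppose that $\cE$ has a gap $c_0$, and put $G=D\Delta^{-1}$. Then $D^*G=\mathrm{Id}$, and $\mathrm{Id}-GD^*$ is the orthogonal projection on $\cA$. Elliptic regularity and Cauchy's estimates, applied in local flat frames, give
\begin{equation}\label{elliptic}
\|Gf\|_{H^1}\lesssim\|f\|,\qquad\|\zeta\|_{C^m}\lesssim_m\|\zeta\|\quad(\zeta\in\cA).
\end{equation}
Here, and in the next lemma, the constants depend on $\cE$ only through $c_0$.

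\subsection{A harmonic form}
The canonical system of $X$ has no base point, so by Bertini's theorem there is a holomorphic $1$-form $\omega$ with simple zeros. We fix one, and we fix a set $Z\subset\wX$ containing one lift of each zero. Put $\theta=\omega+\bar\omega$. On $\wX$ we have $\theta=\dd h$, where $h+ih^*$ is holomorphic and $h,h^*$ are real. The form $\dd h^*$ descends to $X$. The critical points of $h^*$ are the lifts of the zeros of $\omega$, and they are non-degenerate saddles.

\begin{lem}\label{sampling}
If $\cE$ has a gap, then $\|\zeta\|^2\lesssim\sum_{p\in Z}|\zeta(p)|^2$ for all $\zeta\in\cA$.
\end{lem}

\begin{proof}
Near $p\in Z$, write $\zeta=a(\bar z)\dd\bar z$ in a holomorphic coordinate centred at $p$. Let $\chi_p$ be a cutoff equal to $1$ near $p$, with small support. Let $\zeta_0$ be the equivariant form given by $\chi_p\,a(0)\dd\bar z$ near each $p\in Z$, and by $0$ away from the zeros of $\omega$. As these zeros are simple, $v=(\zeta-\zeta_0)/\bar\omega$ is a smooth section. It is antiholomorphic wherever the cutoffs are locally constant, and $\|\partial v\|^2\lesssim\sum|\zeta(p)|^2$. The gap gives the same bound for $\|v\|^2$, and $\zeta=\zeta_0+v\bar\omega$.
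\end{proof}

\section{Proof of Theorem \ref{main1}}\label{sec:main1}

\subsection{Strategy of the proof}
For $z\in\C$, consider on sections of $\cE$ the operator
$$\Delta_z=\e^{zh}\Delta\e^{-zh}=\Delta+B_z,\qquad B_z=2z\nabla_{\theta^\sharp}-z^2|\theta|^2,$$
with domain $H^2$. Its coefficients are defined on $X$. On $L^2(\wX)$, the operator $\Delta_z$ is unitarily equivalent to $\Delta$ when $z$ is imaginary. An eigenvalue would therefore persist along the whole imaginary axis. This is incompatible with the following estimate on the real axis.

\begin{propo}\label{carleman}
If $\cE$ has a gap, there is a sequence of real numbers $\nu\to+\infty$ along which
$$\|u\|\lesssim\nu^{-3/4}\|\Delta_\nu u\|\qquad\text{for all }u\in H^2 .$$
\end{propo}

We first deduce the theorem, and we prove the proposition in \S\ref{sec:osc} and \S\ref{sec:carl}.

\begin{proof}[Proof of Theorem \ref{main1}]
We work on $L^2(\wX)$. By Proposition~\ref{carleman} we can fix $\nu$ such that
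\begin{equation}\label{below}
\|u\|\leq\|(\Delta_\nu-\lambda)u\|\qquad(u\in H^2,\ \lambda\in[0,\Lambda]).
\end{equation}
Let $J=[\lambda-\eta,\lambda+\eta]$ with $\lambda\in[0,\Lambda]$. It suffices to prove $\mu(J)\lesssim1/\log(1/\eta)$ for $\eta$ smaller than a constant. In what follows $|z|\leq2\nu$.

(1) We reduce to a projection of finite trace. Let $Q=E([0,R])$ with $R>\Lambda+1$, let $Q'=1-Q$, and let $A=(\Delta-\lambda)Q'+Q$. Then $\|A^{-1}\|\leq1$. Since $\|B_zu\|\lesssim\|(1+\Delta)^{1/2}u\|$, we can fix $R$, independently of $\lambda$, so that $\|B_zA^{-1}Q'\|\leq1/2$. We have
$$(\Delta_z-\lambda)A^{-1}=1+B_zA^{-1}Q'+(\Delta_z-\lambda-1)Q.$$
Therefore
$$T(z):=(1+B_zA^{-1}Q')^{-1}(\Delta_z-\lambda)A^{-1}=1+L(z)Q,$$
where $L(z)\in\cM$ is holomorphic and uniformly bounded. Put $S(z)=QT(z)Q$, so that $QT(z)=S(z)Q$. Applying $T(z)$ to $Au$, and using $QAu=Qu$, we get
\begin{equation}\label{schur}
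\|S(z)Qu\|\leq2\|(\Delta_z-\lambda)u\|,\qquad\|u\|\lesssim\|(\Delta_z-\lambda)u\|+\|Qu\|.
\end{equation}
Conversely, let $y\in\Ran Q$ and $u=A^{-1}(y-Q'L(\nu)y)$. Then $Qu=y$ and $T(\nu)Au=S(\nu)y$. By \eqref{below},
\begin{equation}\label{Snu}
\|y\|\leq\|u\|\leq\tfrac32\|S(\nu)y\|.
\end{equation}

(2) Let $z=it$ with $t$ real. The subspace $\mathcal V=\e^{ith}\Ran E(J)$ is $\Gamma$-invariant, because $h\circ\gamma-h$ is constant. It has dimension $\mu(J)$, because $\e^{ith}$ commutes with $e_1$. On $\mathcal V$ we have $\|(\Delta_{it}-\lambda)u\|\leq\eta\|u\|$. For small $\eta$, \eqref{schur} shows that $Q$ is bounded below on $\mathcal V$, and that $\|S(it)y\|\leq C\eta\|y\|$ on $Q\mathcal V$. Thus $Q\mathcal V$ is closed and has dimension $\mu(J)$. It meets trivially the spectral subspace of $S(it)^*S(it)$ for $(C^2\eta^2,\infty)$. Hence the spectral subspace for $[0,C^2\eta^2]$, in $\Ran Q$, has dimension at least $\mu(J)$.

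(3) In the algebra $Q\cM Q$, which has finite trace, define
$$\varphi(z)=\tau\log\big(M^{-1}(S(z)^*S(z)+\eta^2)\big),$$
where $M\geq1+\sup\|S(z)\|^2$ is a constant. Then $\varphi$ is continuous and $\varphi\leq0$. It is subharmonic, since
$$\partial_{\bar z}\partial_z\varphi=\eta^2\,\tau\big((S^*S+\eta^2)^{-1}S'^*(SS^*+\eta^2)^{-1}S'\big)\geq0 .$$
By (2), $\varphi(it)\leq\mu(J)\log\eta$ for $|t|\leq2\nu$ and $\eta$ small. By \eqref{Snu}, $\varphi(\nu)\geq-C'$ for a constant $C'$. Let $c_1>0$ be the harmonic measure of the diameter, seen from $\nu$, in the half-disc $\{|z|<2\nu,\ \operatorname{Re}z>0\}$. The maximum principle gives $-C'\leq c_1\mu(J)\log\eta$, which is the required bound. Letting $\eta\to0$ shows that $\mu$ has no atom.
\end{proof}

\subsection{Two oscillatory integrals}\label{sec:osc}
By Dirichlet's approximation theorem, there is a sequence $\nu\to+\infty$ along which
\begin{equation}\label{dirichlet}
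\nu\int_\gamma\dd h^*\to0\quad\text{and}\quad\nu h^*(p)\to0\qquad\text{in }\R/2\pi\Z,
\end{equation}
for all $\gamma$ in a finite generating set of $\Gamma$ and all $p\in Z$. From now on $\nu$ is a large term of this sequence.

Let $\chi_\nu(\gamma)=\exp(i\nu\int_\gamma\dd h^*)$ be the monodromy of $\e^{i\nu h^*}$. Let $\cE_\pm$ be the flat bundle of $\rho\chi_\nu^{\pm1}$, and $\cA_\pm$ its space of antiholomorphic forms. By \eqref{dirichlet} and Hodge theory, there is a real harmonic function $\psi$ on $\wX$ such that $\psi(0)=0$, the function $\e^{i\psi}$ has monodromy $\chi_\nu$, and
$$\delta_\nu:=\|\dd\psi\|_\infty\to0 .$$
Multiplication by $\e^{\pm i\psi}$ maps $\cE$ to $\cE_\pm$. Hence the bundles $\cE_\pm$ have a gap independent of $\nu$, and the estimates of \S\ref{sec:geom} hold for them uniformly.

For $(0,1)$-forms $w$ of $\cE_-$ and $w'$ of $\cE_+$, the function $\e^{2i\nu h^*}\langle w,w'\rangle$ descends to $X$ (scalar products are linear in the first variable). We put
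$$I(w,w')=\int_X\e^{2i\nu h^*}\langle w,w'\rangle .$$

\begin{lem}\label{osc1}
One has $|I(w,w')|\lesssim\nu^{-7/8}\|w\|_{H^1}\|w'\|_{H^1}$.
\end{lem}

\begin{proof}
Assume that both norms equal $1$, and put $q=\langle w,w'\rangle$. Kato's inequality and the Sobolev embedding give $\|q\|_{L^8}+\|\nabla q\|_{L^{8/5}}\lesssim1$. Let $r$ be the distance to the zeros of $\omega$. The vector field $Y=\nabla h^*/|\nabla h^*|^2$ satisfies $|Y|\lesssim r^{-1}$ and $|\operatorname{div}Y|\lesssim r^{-2}$, and $Y\e^{2i\nu h^*}=2i\nu\e^{2i\nu h^*}$. Split the integral with a smooth cutoff between $r=\varepsilon$ and $r=2\varepsilon$, and integrate by parts along $Y$ in the outer part. By H\"older's inequality,
$$|I(w,w')|\lesssim\int_{r\leq2\varepsilon}|q|+\frac1\nu\int_{r\geq\varepsilon}\Big(\frac{|\nabla q|}{r}+\frac{|q|}{r^2}\Big)\lesssim\varepsilon^{7/4}+\nu^{-1}\varepsilon^{-1/4}.$$
Take $\varepsilon=\nu^{-1/2}$.
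\end{proof}

\begin{lem}\label{osc2}
For every $\zeta\in\cA_-$ there is $\zeta'\in\cA_+$ with $\|\zeta'\|\leq\|\zeta\|$ and $|I(\zeta,\zeta')|\gtrsim\nu^{-1}\|\zeta\|^2$.
\end{lem}

\begin{proof}
The form $\zeta_1=\e^{2i\psi}\zeta$ takes values in $\cE_+$, and $\|D^*\zeta_1\|\lesssim\delta_\nu\|\zeta\|$. Let $\zeta'=\zeta_1-GD^*\zeta_1$ be its orthogonal projection on $\cA_+$. Then $\|\zeta'-\zeta_1\|\lesssim\delta_\nu\|\zeta\|$. On a fixed small disc around $p\in Z$, the form $\zeta'-\zeta$ is antiholomorphic and has $L^2$ norm $O(\delta_\nu\|\zeta\|)$. So $|\zeta'(p)-\zeta(p)|\lesssim\delta_\nu\|\zeta\|$.

The Hessian of $h^*$ at $p$ has signature zero. By \eqref{elliptic} and the stationary phase formula \cite[Theorems 7.7.1 and 7.7.5]{Hormander},
$$I(\zeta,\zeta')=\frac\pi\nu\sum_{p\in Z}\frac{\e^{2i\nu h^*(p)}\langle\zeta(p),\zeta'(p)\rangle}{|\det\nabla^2h^*(p)|^{1/2}}+O(\nu^{-2}\|\zeta\|^2).$$
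By \eqref{dirichlet}, each numerator equals $|\zeta(p)|^2+o(\|\zeta\|^2)$. Lemma~\ref{sampling} concludes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{carleman}}\label{sec:carl}
The operator $D$ commutes with multiplication by holomorphic functions, and $D^*$ commutes with multiplication by antiholomorphic ones. Since $h+ih^*$ is holomorphic,
$$\e^{\nu h}D\e^{-\nu h}=\e^{-i\nu h^*}D\e^{i\nu h^*},\qquad\e^{\nu h}D^*\e^{-\nu h}=\e^{i\nu h^*}D^*\e^{-i\nu h^*}.$$
Hence $\Delta_\nu=\e^{i\nu h^*}D^*\e^{-2i\nu h^*}D\e^{i\nu h^*}$. Given $u\in H^2$, put
$$v=\e^{i\nu h^*}u,\qquad w=\e^{-2i\nu h^*}Dv,\qquad f=D^*w .$$
Then $v$ takes values in $\cE_+$, while $w$ and $f$ take values in $\cE_-$, and $\|f\|=\|\Delta_\nu u\|$. Write $w=Gf+\zeta$ with $\zeta\in\cA_-$, and let $\zeta'$ be given by Lemma~\ref{osc2}. We have $I(w,\zeta')=\langle Dv,\zeta'\rangle_{L^2}=0$. By Lemma~\ref{osc1} and \eqref{elliptic},
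$$\nu^{-1}\|\zeta\|^2\lesssim|I(\zeta,\zeta')|=|I(Gf,\zeta')|\lesssim\nu^{-7/8}\|f\|\,\|\zeta\|.$$
It follows that $\|w\|_{H^1}\lesssim\nu^{1/8}\|f\|$. A second application of Lemma~\ref{osc1} gives
$$\|v\|^2=\langle Dv,Gv\rangle_{L^2}=I(w,Gv)\lesssim\nu^{-3/4}\|f\|\,\|v\|.$$
As $\|v\|=\|u\|$, the proposition is proved.\qed

\subsection{The maximal abelian cover}
For abelian covers, the argument of Thomas \cite{Thomas} turns Proposition~\ref{carleman} into a complete answer.

\begin{propo}\label{abelian}
The Laplacian of $[\Gamma,\Gamma]\backslash\wX$ has purely absolutely continuous spectrum.
\end{propo}

\begin{proof}
This operator is the direct integral of the Laplacians twisted by the unitary characters $\chi$ of $\Gamma$. Fix $\chi\neq1$. On the corresponding line bundle, $(\Delta_{it})_{t\in\R}$ is an analytic self-adjoint family with compact resolvent, so its eigenvalues are analytic functions of $t$. If one of them were a constant $\lambda$, the analytic Fredholm theorem would make $\lambda$ an eigenvalue of $\Delta_z$ for all $z\in\C$, against Proposition~\ref{carleman}. So, given a null Borel set $A\subset\R$, for almost every $t$ the operator $\Delta_{it}$ has no eigenvalue in $A$. It is unitarily equivalent to the Laplacian twisted by $\chi\exp(-it\int\theta)$. By Fubini's theorem and the invariance of Haar measure, almost no character has an eigenvalue in $A$. Hence the spectral projection on $A$ vanishes.
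\end{proof}

\section{Flux insertion and absolutely continuous spectrum}\label{sec:main2}

Theorem~\ref{main2} follows from the next estimate by letting $\eta\to0$.

\begin{propo}\label{cubic}
For $\lambda\in[0,\Lambda]$ and $0<\eta\leq1$, one has $\dist(N(\lambda),\Z)\lesssim P^3+\eta P$.
\end{propo}

To prove it we construct a path of families of unitary operators, parametrized by $X$. We compute a Chern--Simons type integral along the path, and find $N(\lambda)$ up to a small error. If $P$ is small, the path is almost closed, so the integral is almost an integer.

\subsection{A moving flux tube}
For $o,x\in\D$ put $m_o(x)=(x-o)/(1-\bar ox)$. For $\gamma\in\Gamma$ we have
$$m_{\gamma o}(\gamma x)=u_\gamma(o)m_o(x),\qquad u_\gamma(o)=\gamma'(o)/|\gamma'(o)|.$$
Fix $r_0>0$ so small that the discs $D_\gamma=\{o:|m_o(\gamma0)|<2r_0\}$ have disjoint closures. Choose a smooth function $w$ of modulus one on $\D$ such that $w(\gamma o)=u_\gamma(o)^{-1}$ for $o\in D_1$ and $\gamma\in\Gamma$. By the chain rule, $\tilde u_\gamma(o):=w(\gamma o)u_\gamma(o)/w(o)$ equals $1$ on all the discs $D_\delta$.

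Choose a smooth function $\sigma:[0,1]\to[0,\pi/2]$ with $\sigma(r)=r$ near $0$ and $\sigma(r)=\pi/2$ for $r\geq r_0$. Writing $m=m_o(\gamma0)$, define
$$b_o(\gamma)=w(o)\frac m{|m|}\sin\sigma(|m|),\qquad s_o(\gamma)=\cos\sigma(|m|),\qquad\beta_o=\begin{pmatrix}b_o&-s_o\\ s_o&\bar b_o\end{pmatrix}.$$
Thus $\beta_o$ is a unitary operator on $\mathcal H=L^2(\wX)\oplus L^2(\wX)$, commuting with all $e_\gamma$. It has the following properties.
\begin{enumerate}
\item[(a)] The function $b_o$ and all its derivatives in $o$ have finite constants $\Lip$, locally uniformly in $o$. Indeed they are restrictions to $\Gamma0$ of smooth functions on the closed disc.
\item[(b)] The function $s_o(\gamma)$ vanishes unless $o$ lies in a compact subset of $D_\gamma$. In particular, locally in $o$, it is non-zero for at most one $\gamma$.
\item[(c)] One has $\beta_{\gamma o}=\diag(\tilde u_\gamma,\tilde u_\gamma^{-1})\,T_\gamma\beta_oT_\gamma^{-1}$. Near any point $o$, either $\tilde u_\gamma\equiv1$ or $s\equiv0$.
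\end{enumerate}
Let $\dd$ denote the differential in $o$, and put $\alpha=\beta^{-1}\dd\beta$. Products of forms are exterior products, so that $\dd\alpha=-\alpha^2$. Where $s\equiv0$, the matrix $\alpha$ is diagonal and $\alpha^2=0$. So $\alpha_{12}$, $\alpha_{21}$ and $\alpha^2$ are locally supported on a single $\gamma$.

Fix a smooth function $\phi:\R\to[0,1]$, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[1,\infty)$. Put $\vartheta(x)=2\pi\phi((x-\lambda)/\eta)$. For $t\in[0,1]$, define on $\mathcal H$
$$U=\diag(\e^{it\vartheta(\Delta)},1),\qquad L=U^{-1}\dot U=\diag(i\vartheta(\Delta),0),\qquad C=U^{-1}\beta U\beta^{-1}.$$
The dot is the derivative in $t$. By (c),
\begin{equation}\label{equiv}
C(t,\gamma o)=T_\gamma C(t,o)T_\gamma^{-1}.
\end{equation}

For a function $f$ as in Proposition~\ref{window}, we have
$$[\beta,\diag(f(\Delta),0)]=\begin{pmatrix}[b,f(\Delta)]&f(\Delta)s\\ sf(\Delta)&0\end{pmatrix}.$$
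This is Hilbert--Schmidt, by Proposition~\ref{window} and $\|e_\gamma f(\Delta)\|_2^2=\int|f|^2\dd\mu$. The same holds with $\beta$ replaced by $\alpha$ or by their derivatives. Take $f=\e^{it\vartheta}-1$. We find that $C-1=U^{-1}[\beta,U-1]\beta^{-1}$ is a smooth function of $(t,o)$ with values in the Hilbert--Schmidt operators.

At $t=0$ we have $C=1$. At $t=1$, the function $\e^{i\vartheta}-1$ is supported in $[\lambda-\eta,\lambda+\eta]$. The second part of Proposition~\ref{window} then gives, uniformly in $o$ by \eqref{equiv},
\begin{equation}\label{small}
\|C(1,o)-1\|_2+\|\dd C(1,o)\|_2\lesssim\varepsilon:=(P^2+\eta P)^{1/2}.
\end{equation}

\subsection{An integer}
Let $C(t,o)$ be any smooth family of invertible operators in $1+\{\text{Hilbert--Schmidt}\}$ satisfying \eqref{equiv}, with $t$ in an interval or a circle $I$. We define
$$\mathcal W(C)=\frac1{8\pi^2}\int_I\dd t\int_X\Tr\big(C^{-1}\dot C\,(C^{-1}\dd C)^2\big).$$
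This is the integral over $I\times X$ of the usual $3$-form $\frac1{24\pi^2}\Tr(C^{-1}\dd_{t,o}C)^3$.

\begin{lem}\label{integer}
If $I$ is a circle, then $\mathcal W(C)\in\Z$.
\end{lem}

\begin{proof}
Let $\Pi_j$ be finite rank projections increasing to the identity of $L^2(\cF)\oplus L^2(\cF)$. Let $\chi:\R\to[0,1]$ be smooth, equal to $1$ near $0$ and supported in $[-1,1]$. Put
$$\chi_j(o)=\sum_\gamma\chi\big(d(o,\gamma0)/j\big)\,T_\gamma\Pi_jT_\gamma^{-1}.$$
This family is equivariant, tends strongly to $1$, and satisfies $\|\dd\chi_j\|=O(1/j)$. Hence $C_j=1+\chi_j(C-1)\chi_j$ tends to $C$ in the $C^1$ Hilbert--Schmidt topology. So $C_j$ is invertible for large $j$, and $\mathcal W(C_j)\to\mathcal W(C)$.

As $\Gamma$ is residually finite, it has a normal subgroup $\Gamma'$ of finite index whose non-trivial elements satisfy $|\gamma|>2j+2$. Locally in $o$, the operator $C_j-1$ only involves a finite set of $\gamma$ which injects into $\Gamma/\Gamma'$. So $C_j$ induces an automorphism of the flat bundle of finite rank over $I\times X$ with fibre $\ell^2(\Gamma/\Gamma')\otimes\Ran\Pi_j$, and the $3$-form is unchanged. By Chern--Weil theory, $\pm\mathcal W(C_j)$ is the integral of $\mathrm{ch}_2=\frac12c_1^2-c_2$ for the bundle over $S^1\times I\times X$ obtained by clutching with this automorphism. This $4$-manifold is spin, so $c_1^2$ is even and $\mathcal W(C_j)\in\Z$.
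\end{proof}

\subsection{Computing the integral}
We return to the family $C=U^{-1}\beta U\beta^{-1}$, with $I=[0,1]$. The following computation is a variant of the Polyakov--Wiegmann identity \cite{PW}.

\begin{lem}\label{formula}
One has $\displaystyle\mathcal W(C)=\frac1{2\pi}\int(\vartheta-\sin\vartheta)\,\dd\mu$.
\end{lem}

\begin{proof}
Put
$$M=U^{-1}\alpha U-\alpha,\qquad M'=UMU^{-1}=\alpha-U\alpha U^{-1},\qquad L^\beta=\beta^{-1}L\beta .$$
The operators $M$, $M'$, $L^\beta-L$ and $[L^\beta,\alpha]$ are Hilbert--Schmidt. Differentiating $C$, we find
$$C^{-1}\dd C=\beta M\beta^{-1},\qquad C^{-1}\dot C=\beta(L-U^{-1}L^\beta U)\beta^{-1}.$$
Hence
\begin{equation}\label{twoterms}
\Tr\big(C^{-1}\dot C(C^{-1}\dd C)^2\big)=\Tr(LM^2)-\Tr(L^\beta M'^2).
\end{equation}

(1) We show that the second term is exact on $X$. From $\dd\alpha=-\alpha^2$ we get
$$\dd M'=U\alpha^2U^{-1}-\alpha^2,\qquad M'^2=\alpha M'+M'\alpha+\dd M'.$$
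Since $\alpha^2$ is locally supported on a single $\gamma$, \eqref{traceclass} shows that $\dd M'$ and $L\alpha^2$ are trace class. As $L$ commutes with $U$, we have $\Tr(L\,\dd M')=0$.

In local coordinates $(o_1,o_2)$, write $\alpha=\alpha_1\dd o_1+\alpha_2\dd o_2$, and similarly for $M$ and $M'$. The coefficient of the $2$-form $L^\beta(\alpha M'+M'\alpha)-[L^\beta,\alpha]M'$ is
$$[\alpha_1,L^\beta M_2']-[\alpha_2,L^\beta M_1'].$$
This operator is trace class, and we compute its trace as the sum of the traces of its diagonal blocks $e_\gamma(\cdot)e_\gamma$. The $\alpha_j$ commute with $e_\gamma$, and $e_\gamma L^\beta$ is trace class by \eqref{traceclass}. So each block has trace zero. Since $\dd L^\beta=[L^\beta,\alpha]$, we obtain
$$\Tr(L^\beta M'^2)=\Tr([L^\beta,\alpha]M')+\Tr\big((L^\beta-L)\,\dd M'\big)=\dd\Tr\big((L^\beta-L)M'\big).$$
By (c), the $1$-form $\Tr((L^\beta-L)M')$ is $\Gamma$-invariant. Indeed, where $\tilde u_\gamma$ is not identically $1$, the matrix $\beta$ is diagonal, and the scalar factors cancel in $L^\beta$ and $M'$. By Stokes' formula, the second term of \eqref{twoterms} has integral zero over $X$.

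(2) Put $V=\e^{it\vartheta(\Delta)}$ and $\ell=i\vartheta(\Delta)$. The matrix entries of $M$ are
$$M_{11}=V^{-1}\alpha_{11}V-\alpha_{11},\qquad M_{12}=(V^{-1}-1)\alpha_{12},\qquad M_{21}=\alpha_{21}(V-1),$$
and $M_{22}=0$. Thus $\Tr(LM^2)=\Tr(\ell M_{11}^2)+\Tr(\ell M_{12}M_{21})$.

We claim that $\Tr(\ell M_{11}^2)=0$. Consider the transposition $A\mapsto A^T$ for the bilinear form $\int uv$ on $L^2(\wX)$. It fixes multiplication operators. Because $\Delta$ is \emph{real}, it also fixes functions of $\Delta$. The two components $A_1,A_2$ of the $1$-form $M_{11}$ therefore satisfy $A_j^T=-VA_jV^{-1}$. Hence
$$\Tr(\ell A_1A_2)=\Tr(A_2^TA_1^T\ell)=\Tr(VA_2A_1V^{-1}\ell)=\Tr(\ell A_2A_1),$$
which proves the claim.

For the remaining term, write $\alpha_{12}\alpha_{21}=\sum_\gamma\varpi_\gamma e_\gamma$, where $\varpi_\gamma$ is a scalar $2$-form supported in $D_\gamma$. By \eqref{traceclass},
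$$\Tr(\ell M_{12}M_{21})=\Big(\sum_\gamma\varpi_\gamma\Big)\int i\vartheta\,(2-2\cos t\vartheta)\,\dd\mu .$$
We have $\alpha_{12}\alpha_{21}=(\alpha^2)_{11}=-\dd\alpha_{11}$. On $\partial D_1$, the coefficient of $e_1$ in $\alpha_{11}$ is $\bar b\,\dd b$ with $b=-o/|o|$. So, by (c),
$$\int_X\sum_\gamma\varpi_\gamma=\int_{D_1}\varpi_1=-\int_{\partial D_1}\bar b\,\dd b=-2\pi i .$$
Therefore \eqref{twoterms} has integral $4\pi\int\vartheta(1-\cos t\vartheta)\,\dd\mu$ over $X$. It remains to integrate over $t\in[0,1]$ and divide by $8\pi^2$.
\end{proof}

\subsection{Proof of Theorem \ref{main2}}
We prove Proposition~\ref{cubic}. The function $(\vartheta-\sin\vartheta)/2\pi$ takes values in $[0,1]$. It equals $1$ below $\lambda-\eta$ and $0$ above $\lambda+\eta$. By Lemma~\ref{formula},
$$|\mathcal W(C)-N(\lambda)|\leq\mu([\lambda-\eta,\lambda+\eta])\leq2\eta P .$$
We claim that $\dist(\mathcal W(C),\Z)\lesssim\varepsilon^3$, with $\varepsilon$ as in \eqref{small}. This is trivial unless $\varepsilon$ is small, so we may assume $\|C(1,o)-1\|\leq1/2$ for all $o$. Extend the family by
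$$C(t,o)=1+(2-t)\big(C(1,o)-1\big),\qquad t\in[1,2].$$
These operators are invertible and satisfy \eqref{equiv}. By \eqref{small}, the new piece contributes $O(\varepsilon^3)$ to $\mathcal W$. The extended family is a loop, which becomes smooth after a reparametrization of $t$. The claim now follows from Lemma~\ref{integer}.

Finally $\varepsilon^3\lesssim P^3+\eta P$, because $\eta P\lesssim1$. This proves Proposition~\ref{cubic}. For almost every $\lambda$ we have $P\to\pi N'(\lambda)<\infty$ as $\eta\to0$, and so $\dist(N(\lambda),\Z)\lesssim N'(\lambda)^3$.\qed

\subsection{Bands and random covers}

\begin{proof}[Proof of Corollary \ref{bands}]
By Theorem~\ref{main1}, the non-decreasing function $N$ is continuous. It vanishes at $0$, and it tends to infinity because $\tau(1)=\infty$. Put
$$a_k=\max\{\lambda:N(\lambda)=k-1\},\qquad b_k=\min\{\lambda:N(\lambda)=k\}.$$
Then $\lambda_0=a_1$, $a_k<b_k\leq a_{k+1}$, and $\mu$ vanishes on $[b_k,a_{k+1}]$. On $(a_k,b_k)$ we have $N\notin\Z$, so $N'>0$ almost everywhere there by Theorem~\ref{main2}. Hence $\mu$ and its absolutely continuous part $N'\dd\lambda$ both have support $\bigcup_k[a_k,b_k]$. Since $\mu$ and $E$ have the same null sets, these supports are $\Sp(\Delta)$ and $\Sp_{\rm ac}(\Delta)$.

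Let $\Psi(u)=\int_0^u\dist(v,\Z)^{-1/3}\dd v$. This function is H\"older continuous with exponent $2/3$ on bounded sets. On an interval $J=[a,b]\subset\Sp(\Delta)\cap[0,\Lambda]$, the non-decreasing function $\Psi\circ N$ has derivative at least $c$ almost everywhere, by Theorem~\ref{main2}. Therefore
$$c|J|\leq\Psi(N(b))-\Psi(N(a))\lesssim\mu(J)^{2/3}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Let $F_n(\gamma)$ be the number of fixed points of the permutation associated to $\gamma$, and let $p_t$ be the heat kernel of $\wX$. Unfolding the heat trace as in \cite[\S2]{HMN}, we have
$$\frac1n\Tr\e^{-t\Delta_{X_n}}=\sum_{\gamma\in\Gamma}\frac{F_n(\gamma)}n\int_\cF p_t(x,\gamma x)\,\dd x .$$
Magee and Puder \cite{MP} proved that the expectation of $F_n(\gamma)$ stays bounded as $n\to\infty$, for each $\gamma\neq1$. By dominated convergence, for each $t>0$ the right-hand side tends in probability to the term $\gamma=1$, which is $\int\e^{-t\lambda}\dd\mu(\lambda)$.

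Let $N_n(\lambda)$ be the number of eigenvalues of $X_n$ in $[0,\lambda]$. Convergence of the Laplace transforms implies that $N_n/n\to N$ in probability at the continuity points of $N$. Since $N$ is continuous and all these functions are monotone, the convergence is uniform on $[0,\Lambda]$. The theorem now follows from Theorem~\ref{main1} and Corollary~\ref{bands}.
\end{proof}

\end{document}
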